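\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Higher normality for subvarieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
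\subjclass[2020]{14M07 (Primary); 14F17, 14J60, 14M10 (Secondary)}
\keywords{Small codimension, $k$-normality, Hartshorne's conjecture, Atiyah class, Chern roots.}

\begin{abstract}
A conjecture of Peskine--Van de Ven and Zak asserts that a smooth $n$-fold $X\subset\PP^{n+e}$ satisfies $\HH^i(I_X(j))=0$ for $i\geq 1$, $j\geq 0$ and $i+j<n/(e-1)$. It extends Zak's theorem on linear normality to all degrees.

We prove the conjecture in every codimension, for all but finitely many dimensions, and we obtain the vanishing in a larger range than predicted. In codimension two we show that $X$ is $k$-normal for all $k\leq 2n-3$ as soon as $n\geq 4$, which is about twice the predicted range.

The main tool is the Cayley--Hamilton identity for curvature, which forces a non-zero cohomology class to come from another one of lower twist. This mechanism stops at twists that are sums of Chern roots of the normal bundle. We get past these by showing that, in large dimension, the small Chern roots belong to line bundles.
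\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hartshorne's conjecture \cite{Har} says that a smooth $n$-fold $X\subset\PP^{n+e}$ with $n>2e$ is a complete intersection. It is open in every codimension $e\geq 2$, however large $n$ may be. Most of the evidence consists of theorems saying that $X$ has some of the cohomological properties of a complete intersection.

For a complete intersection, the groups $\HH^i(I_X(j))$ vanish for all $1\leq i\leq n$ and all $j$. For an arbitrary smooth $X$, they vanish for $j<0$ by Kodaira's theorem, and for $j=0$ and $i\leq n-e+1$ by Barth's theorem \cite{Bar70}. Positive twists are much harder, because the usual vanishing theorems no longer apply. Recall that $X$ is called \emph{$k$-normal} if $\HH^1(I_X(k))=0$. Zak \cite{Zak} proved that $X$ is $1$-normal when $n>2(e-1)$.

The expected statement for all twists goes back to Peskine and Van de Ven and to Zak (see the problem lists \cite{Sch,BC}).

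\begin{conjecture}[Peskine--Van de Ven, Zak]\label{conj}
Let $X\subset\PP^{n+e}$ be a smooth complex projective variety of dimension $n$ and codimension $e\geq 2$. Then $\HH^i(I_X(j))=0$ for all $i\geq 1$ and $j\geq 0$ with
\[i+j<\frac{n}{e-1}.\]
\end{conjecture}

Earlier work on twists $j\geq 2$ is mostly concerned with codimension two. Peternell, Le Potier and Schneider \cite{PLS} proved quadratic normality in large dimension by means of vanishing theorems for the normal bundle; see also Ein \cite{Ein}. Alzati and Ottaviani \cite{AO} proved $k$-normality in codimension two under a lower bound for $n$ that is linear in $k$, with a larger constant than the conjectured one.

Our main result gives the conjectured bound in arbitrary codimension, provided that the dimension is large.

\begin{theorem}[{Corollary \ref{cor-conj}}]\label{intro-conj}
For each $e\geq 2$, there is an integer $n_0(e)$ such that Conjecture \ref{conj} holds for every $X$ of codimension $e$ and dimension $n\geq n_0(e)$. In particular, such an $X$ is $k$-normal whenever $n>(k+1)(e-1)$.
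\end{theorem}

No assumption is made on the degree of $X$ or on the degrees of its equations. The theorem does fall short of the full conjecture: for each $e\geq 3$ it leaves finitely many dimensions open, and we do not compute $n_0(e)$.

\subsection{A larger range of vanishing}

Theorem \ref{intro-conj} follows from a stronger statement. Put
\[\vartheta_e:=\frac{1+4^{-e}}{e-1}.\]

\begin{theorem}[{Theorem \ref{thm-main}}]\label{intro-main}
For each $e\geq 2$, there is an integer $n_1(e)$ with the following property. If $X\subset\PP^{n+e}$ is smooth of dimension $n\geq n_1(e)$, then $\HH^i(I_X(j))=0$ whenever
\[i\geq 1,\qquad 0\leq j\leq\vartheta_e n,\qquad i+(1-2^{-e})j\leq n-e-2^{e+1}.\]
\end{theorem}

Thus the factor $e-1$ is needed only for the twist $j$, and not for the cohomological degree $i$. Under a numerical hypothesis it is not needed for $j$ either, and all constants become explicit. When $n\geq 3e$, the total Chern class of the normal bundle $N$ can be written as $\prod_{a=1}^e(1+x_aH)$, where $H$ is the hyperplane class and $x_a\in\CC$. We call the $x_a$ the \emph{roots} of $N$. For a complete intersection they are the degrees of the equations.

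\begin{theorem}[{Corollary \ref{cor-explicit}}]\label{intro-explicit}
Let $X\subset\PP^{n+e}$ be smooth of dimension $n$, and let $i\geq 1$ and $j\geq 0$ satisfy
\[i+(1-2^{-e})j\leq n-e-2^{e+1}.\]
If no non-empty subfamily of the roots of $N$ has its sum in $\{1,\dots,j\}$, then $\HH^i(I_X(j))=0$.
\end{theorem}

\subsection{Codimension two}

In codimension two, we can work with a rank two bundle on the ambient space instead of the normal bundle. This gives a better range, with no numerical hypothesis.

\begin{theorem}[{Theorem \ref{thm-codim2}}]\label{intro-codim2}
Let $X\subset\PP^{n+2}$ be smooth of dimension $n\geq 4$. Then $\HH^i(I_X(j))=0$ for all $i\geq 1$ and $j\geq 0$ with $2i+j\leq 2n-1$. Moreover, if $X$ lies on a hypersurface of degree at most $2n-1$, then $X$ is a complete intersection.
\end{theorem}

Hence $X$ is $k$-normal for $k\leq 2n-3$, whereas Conjecture \ref{conj} asks for $k\leq n-2$. The second assertion was proved by Ran \cite{Ran} for hypersurfaces of degree at most $n$.

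\subsection{A descent method}\label{subsec-method}

Let $h\in\HH^1(\Omega^1_{\PP})$ be the hyperplane class of $\PP=\PP^{n+e}$. The proof has three steps.

\medskip
\textbf{Step 1: Nilpotence}

The Atiyah class \cite{Ati} of a vector bundle $E$ annihilates the cohomology of $E$. By the Cayley--Hamilton identity, so does the top Chern class of $E$. We apply this to the exterior powers of the conormal bundle. The outcome is that a class $\alpha\in\HH^q(\oh_X(t))$ satisfies $h^{c}\alpha=0$ in $\HH^{q+c}(\Omega^c_{\PP}(t)|_X)$, with $c=2^e$, unless $t$ is a sum of roots of $N$. The exponent depends neither on $t$ nor on $n$.

\medskip
\textbf{Step 2: Descent}

Multiplication by $h$ is a connecting map of the Koszul complex. So if $\alpha\neq 0$, then $\HH^{q+k-1}(\oh_X(t-k))\neq 0$ for some $1\leq k\leq c$. The twist falls faster than the cohomological degree rises. After repeating this, we reach a group that vanishes by Kodaira's or Barth's theorem.

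\medskip
\textbf{Step 3: Small roots}

It remains to treat the twists that are sums of roots. We prove that, for $n\gg 0$, all the roots up to $\vartheta_e n$ belong to a quotient bundle of $N$ that is built from line bundles (Theorem \ref{thm-split}). The groups that obstruct Step 1 then become Hodge groups of $X$, and they vanish by Barth's theorem.

The difficulty is that the other roots may be arbitrarily large. We first compare the roots with the Harder--Narasimhan slopes of $N$, one order of magnitude at a time. Integrality then turns the comparison into an equality for the small roots, with the help of a second application of Steps 1 and 2.

\begin{remark}
Step 3 builds on several known ideas. Schwarzenberger's integrality conditions are a classical tool for bundles of small rank; see \cite{OSS}, and \cite{BV} for splitting in large dimension. Positivity of Segre classes was used to constrain the normal bundle in codimension two by Holme and Schneider \cite{HS}. Bounds for the degrees of quotients of $N$ appear in the work of Ellia, Franco and Gruson \cite{EFG}, and in Fedorov's recent proof \cite{Fed} of the Barth--Ionescu conjecture on varieties of small degree. Steps 1 and 2 may be compared with the restrictions on the cohomology of bundles of small rank found in \cite{EG,KPR}.
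\end{remark}

\subsection*{Plan of the paper}

Section \ref{sec-roots} collects what we need about Chern roots and slopes. Steps 1 and 2 are carried out in Section \ref{sec-descent}, which contains the proof of Theorem \ref{intro-explicit}. Step 3 occupies Section \ref{sec-small}. Theorem \ref{intro-codim2} is proved in Section \ref{sec-codim2}, independently of Section \ref{sec-small}. Theorems \ref{intro-main} and \ref{intro-conj} are deduced in Section \ref{sec-app}.

\subsection*{Notations and conventions}\leavevmode

\begin{itemize}
\item The base field is $\CC$. We write $\PP=\PP^{n+e}$ and $V=\HH^0(\oh_{\PP}(1))$. The subvariety $X\subset\PP$ is always smooth and connected, of dimension $n$ and codimension $e\geq 2$.
\item The normal bundle of $X$ is $N$. Since $N(-1)$ is globally generated, every quotient bundle of $N$ is ample and globally generated.
\item The hyperplane class and its pullbacks are denoted by $H$. For a cycle class $z$ of codimension $t$ on a smooth projective variety mapping birationally to $X$, we put $\langle z\rangle:=z.H^{n-t}/H^n$.
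\item The slope of a torsion-free sheaf $E$ is $\langle c_1(E)\rangle/\rk E$. By \emph{the slopes} of $E$ we mean the slopes of its Harder--Narasimhan factors, repeated according to rank and listed in increasing order.
\item For numbers $x_a$ and a set $J$ of indices, $x_J:=\sum_{a\in J}x_a$.
\end{itemize}

\section{Chern roots and slopes}\label{sec-roots}

\subsection{Topology}

\begin{theorem}[{\cite{Bar70,Lar}}]\label{thm-BL}
We have $\pi_k(\PP,X)=0$ for $k\leq n-e+1$, and $\HH^k(\PP,\ZZ)\to\HH^k(X,\ZZ)$ is bijective for $k\leq n-e$.
\end{theorem}

In particular, $\HH^q(\Omega^p_X)=0$ if $p\neq q$ and $p+q\leq n-e$. If $n\geq e+2$, then $X$ is simply connected and $\Pic(X)=\ZZ H$. For the rest of this section we assume $n\geq 3e$.

\begin{definition}
A vector bundle $E$ of rank $\rho$ on $X$ \emph{has roots} $x_1,\dots,x_\rho\in\CC$ if $c(E)=\prod_a(1+x_aH)$ in $\HH^*(X,\CC)$.
\end{definition}

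By Theorem \ref{thm-BL}, every bundle of rank at most $e$ has roots, and they are unique up to order. Duals, tensor products and exterior powers of bundles with roots have roots given by the usual rules. For example, $\Lambda^kE$ has the roots $x_J$ with $|J|=k$.

\begin{lemma}\label{lem-integral}
Let $E$ have roots $x_1,\dots,x_\rho$, and let $f$ be an integer-valued polynomial of degree at most $(n-e)/2$. Then $\sum_af(x_a)\in\ZZ$.
\end{lemma}

\begin{proof}
It suffices to treat $f(T)=\binom{T}{m}$ with $2m\leq n-e$. By Theorem \ref{thm-BL}, a linear embedding $\PP^m\to\PP$ is homotopic to a continuous map $\varphi\colon\PP^m\to X$. We have
\[\int_{\PP^m}\ch\big(\varphi^*E(-m)\big)\td(\PP^m)=\sum_a\binom{x_a}{m}.\]
The left side is an integer, because the topological K-group of $\PP^m$ is generated by the line bundles $\oh_{\PP^m}(t)$.
\end{proof}

\subsection{Positivity}

We use two standard facts. First, the Schur classes of a globally generated bundle have non-negative degree against products of globally generated divisors \cite[Example 12.1.7]{Ful}. Second, Le Potier's theorem \cite[Theorem 7.3.5]{Laz} says that an ample bundle $E$ on $X$ satisfies
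\begin{equation}\label{eq-LP}
\HH^q(E^\vee)=0\qquad\text{for }q\leq n-\rk E.
\end{equation}

\begin{theorem}[{\cite[Theorem 1]{Scho}}]\label{thm-schoenberg}
Let $f(z)=\gamma_0+\gamma_1z+\dots+\gamma_ez^e$ be a real polynomial with $\gamma_0,\gamma_e>0$. Suppose that all minors of order at most $k$ of the infinite Toeplitz matrix $(\gamma_{b-a})$ are non-negative. Then $f$ has no zeros in the sector $|\arg z|<k\pi/(e+k-1)$.
\end{theorem}

\begin{lemma}\label{lem-sector}
Every root $x$ of $N$ is non-zero and satisfies $|\arg x|\leq\pi e^2/n$.
\end{lemma}

\begin{proof}
Write $c_i(N)=\gamma_iH^i$, so that $\sum_i\gamma_iz^i=\prod_a(1+x_az)$. By the self-intersection formula, $\gamma_e=\deg X>0$. Let $k=\lfloor n/e\rfloor$. A minor of order at most $k$ of $(\gamma_{b-a})$ is either identically zero or a skew Schur polynomial in the $x_a$ of degree at most $ke\leq n$. It is therefore a sum of Schur polynomials of degree at most $n$, and so it is non-negative. Theorem \ref{thm-schoenberg} gives $|\arg x_a|\leq(e-1)\pi/(e+k-1)\leq\pi e^2/n$.
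\end{proof}

\subsection{Bogomolov's inequality}

\begin{lemma}\label{lem-bog}
Let $Q$ be a torsion-free sheaf on $X$ with slopes $\sigma_1,\dots,\sigma_k$. Let $\mu\colon X'\to X$ be a birational morphism from a smooth projective variety, which is an isomorphism over an open set $U$ whose complement has codimension at least two. If $Q'$ is a torsion-free sheaf on $X'$ that agrees with $Q$ over $U$, then
\[\langle 2\ch_2(Q')\rangle\leq\sum_a\sigma_a^2.\]
\end{lemma}

\begin{proof}
Extend the Harder--Narasimhan filtration of $Q|_U$ to a filtration of $Q'$ by saturated subsheaves. Exceptional divisors have degree zero with respect to the nef and big class $H$. So the graded pieces $G$ are $H$-semistable and have the same slopes as on $X$. Bogomolov's inequality holds for nef polarisations \cite[Theorem 3.2]{Lan}. Together with the Hodge index theorem, it gives
\[\langle 2\ch_2(G)\rangle\leq\frac{\langle c_1(G)^2\rangle}{\rk G}\leq\frac{\langle c_1(G)\rangle^2}{\rk G}.\]
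Now sum over the graded pieces.
\end{proof}

\begin{lemma}\label{lem-equality}
Let $Q$ be a vector bundle on $X$ whose slopes $\sigma_a$ are integers, and assume that $\langle 2\ch_2(Q)\rangle=\sum_a\sigma_a^2$. Then $Q$ is an iterated extension of the line bundles $\oh_X(\sigma_a)$.
\end{lemma}

\begin{proof}
Let $G$ be a Harder--Narasimhan factor of $Q$, of slope $b$. Equality holds for $G$ in the previous proof, so $c_1(G(-b))=0$ and $\langle\ch_2(G(-b))\rangle=0$. Bogomolov's inequality for $G^{\vee\vee}$ shows that $G^{\vee\vee}/G$ is supported in codimension at least three, and that $\langle\ch_2(G^{\vee\vee}(-b))\rangle=0$.

By \cite[Theorem 2]{Sim}, a semistable reflexive sheaf with $\langle\ch_1\rangle=\langle\ch_2\rangle=0$ is an iterated extension of stable bundles with vanishing Chern classes. These are flat by \cite{UY}, hence trivial, as $X$ is simply connected.

Thus $Q$ is an iterated extension of the $\oh_X(\sigma_a)$ on an open set $U$ whose complement has codimension at least three. For every vector bundle $F$ on $X$ we have $\HH^q(X,F)=\HH^q(U,F)$ for $q=0,1$. The case $q=1$ extends the iterated extension to $X$, and the case $q=0$ identifies it with $Q$.
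\end{proof}

\begin{lemma}\label{lem-major}
Let $\sigma_1\leq\dots\leq\sigma_k$ and $\xi_1,\dots,\xi_k$ be real numbers, and put $D_l=\sum_{a\leq l}(\sigma_a-\xi_a)$. Assume that $D_l\geq 0$ for all $l$, that $D_k=0$, and that $\sum_a\xi_a^2\leq\sum_a\sigma_a^2$. Then $\sigma_a=\xi_a$ for all $a$.
\end{lemma}

\begin{proof}
Summation by parts gives
\[\sum_a\xi_a^2-\sum_a\sigma_a^2=\sum_a(\xi_a-\sigma_a)^2+2\sum_{l<k}(\sigma_{l+1}-\sigma_l)D_l.\qedhere\]
\end{proof}

\section{Descent}\label{sec-descent}

\subsection{Nilpotence}

\begin{lemma}\label{lem-CH}
Let $E$ be a vector bundle of rank $\rho$ on a smooth projective variety $Y$. Then for every $\alpha\in\HH^q(\Omega^p_Y\otimes E)$, we have
\[c_\rho(E)\wedge\alpha=0\quad\text{in }\HH^{q+\rho}(\Omega_Y^{p+\rho}\otimes E).\]
\end{lemma}

\begin{proof}
Choose a Hermitian metric on $E$, with Chern connection $D'+\bar\partial$ and curvature $\Theta=D'\bar\partial+\bar\partial D'$. Represent $\alpha$ by a $\bar\partial$-closed $E$-valued $(p,q)$-form. Then $\Theta\alpha=\bar\partial D'\alpha$.

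Locally, $\Theta$ is a matrix over the commutative algebra of forms of even degree. Its adjugate $\Psi$ is a global $\mathrm{End}(E)$-valued form of type $(\rho-1,\rho-1)$, and $\Psi\Theta=\det\Theta\cdot\mathrm{id}$. By the Cayley--Hamilton identity, $\Psi$ is a polynomial in $\Theta$ whose coefficients are constant multiples of Chern forms. So $\bar\partial\Psi=0$ by the Bianchi identity. Hence
\[\det\Theta\wedge\alpha=\Psi\,\bar\partial D'\alpha=\bar\partial(\Psi D'\alpha).\]
Finally, $\det\Theta$ represents a non-zero multiple of $c_\rho(E)$.
\end{proof}

Lemma \ref{lem-CH} involves forms on $X$, while the Koszul complex involves forms on $\PP$. The next proposition passes from one to the other. We write $\Omega^k:=\Omega^k_{\PP}|_X$, and we regard $h$ as a class in $\HH^1(X,\Omega^1)$.

\begin{proposition}\label{prop-nil}
Let $E$ be a vector bundle on $X$, let $q\geq 0$, and put $c=2^e\rk E$. Assume that for each $0\leq a\leq e$, the bundle $\Lambda^aN^\vee\otimes E$ has a filtration by subbundles in which every graded piece $G$ satisfies one of the following conditions:
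\begin{enumerate}[(a)]
\item $G$ has roots, and none of them is zero;
\item $G\cong\oh_X$, $a\geq 1$ and $q+2c\leq n-e$.
\end{enumerate}
Then $h^c\alpha=0$ in $\HH^{q+c}(\Omega^c\otimes E)$ for every $\alpha\in\HH^q(E)$.
\end{proposition}

\begin{proof}
Filter the graded $\Omega^\bullet$-module $\Omega^\bullet\otimes E$ by the powers of the ideal generated by $N^\vee\subset\Omega^1$. The graded pieces are $\Omega_X^{\bullet-a}\otimes\Lambda^aN^\vee\otimes E$ for $0\leq a\leq e$. Refining by the given filtrations, we get graded submodules
\[\Omega^\bullet\otimes E=\cF_0^\bullet\supset\cF_1^\bullet\supset\dots\supset\cF_l^\bullet=0,\qquad\cF_s^\bullet/\cF_{s+1}^\bullet=\Omega_X^{\bullet-a_s}\otimes G_s.\]
Put $r_s=\rk G_0+\dots+\rk G_{s-1}$, so that $r_0=0$ and $r_l=c$.

We show by induction on $s$ that $h^{r_s}\alpha$ is the image of a class $\alpha_s\in\HH^{q+r_s}(\cF_s^{r_s})$. Take $\alpha_0=\alpha$. Given $\alpha_s$, consider its image
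\[\bar\alpha_s\in\HH^{q+r_s}(\Omega_X^{r_s-a_s}\otimes G_s).\]
In case (a), Lemma \ref{lem-CH} gives $h^{\rk G_s}\bar\alpha_s=0$. In case (b), the whole group vanishes by Theorem \ref{thm-BL}, because $q+r_s>r_s-a_s$ and the sum of these two numbers is at most $n-e$. In both cases $h^{\rk G_s}\alpha_s$ lifts to $\cF_{s+1}^\bullet$, which defines $\alpha_{s+1}$. The case $s=l$ is the assertion.
\end{proof}

\subsection{Lowering the twist}

\begin{lemma}\label{lem-descent}
Let $E$ be a coherent sheaf on $\PP$, and let $0\neq\alpha\in\HH^q(E)$ satisfy $h^c\alpha=0$ in $\HH^{q+c}(\Omega^c_{\PP}\otimes E)$. Then there is an integer $1\leq k\leq c$ such that
\[\HH^{q+k-1}(E(-k))\neq 0,\]
and such that $\alpha\in V\cdot\HH^q(E(-1))$ if $k=1$.
\end{lemma}

\begin{proof}
The extension class of the Euler sequence is a non-zero multiple of $h$. So the connecting maps of its exterior powers
\[0\to\Omega^k_{\PP}\otimes E\to\Lambda^kV\otimes E(-k)\to\Omega_{\PP}^{k-1}\otimes E\to 0\]
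are multiplication by $h$, up to non-zero scalars. Take the least $k$ with $h^k\alpha=0$. Then $h^{k-1}\alpha$ is non-zero and lies in the image of $\Lambda^kV\otimes\HH^{q+k-1}(E(-k))$.
\end{proof}

We apply this first to the ideal sheaf.

\begin{proposition}\label{prop-ideal}
Let $i\geq 1$ and $j\geq 0$ satisfy $i+(1-2^{-e})j\leq n-e-2^{e+1}$. Let
\[0\to N_+\to N\to Q\to 0\]
be an exact sequence of vector bundles, where $Q$ is zero or an iterated extension of line bundles $\oh_X(b_1),\dots,\oh_X(b_m)$. Let $y_a$ be the roots of $N_+$. Assume that
\[y_J+b_K\notin\{1,\dots,j\}\qquad\text{for all }J\neq\varnothing\text{ and all }K.\]
Then $\HH^i(I_X(j))=0$.
\end{proposition}

\begin{proof}
The inequality forces $n\geq 3e$, so the roots are defined. Put $c=2^e$, $\beta=1-1/c$ and $B=n-e-2c$. We prove by induction on $t$ that
\[\HH^{q+1}(I_X(t))=0\qquad\text{for }0\leq t\leq j,\ q\geq 0,\ q+\beta t\leq B.\]
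For $q\geq 1$ this group is $\HH^q(\oh_X(t))$. For $q=0$ it is the cokernel of $\mathrm{Sym}^tV\to\HH^0(\oh_X(t))$. The case $t=0$ follows from Theorem \ref{thm-BL}.

Let $t\geq 1$. The bundle $\Lambda^aN^\vee(t)$ has a filtration with graded pieces $\Lambda^{a-|K|}N_+^\vee(t-b_K)$. If $|K|<a$, the roots $t-b_K-y_J$ of this piece are non-zero by assumption. If $|K|=a$, the piece is $\oh_X(t-b_K)$. Either it has a non-zero root, or it is trivial. In the latter case $a\geq 1$, because $t\neq 0$. Since $q\leq B$, Proposition \ref{prop-nil} applies to $E=\oh_X(t)$.

Let $0\neq\alpha\in\HH^q(\oh_X(t))$, and take $k$ as in Lemma \ref{lem-descent}. Then $\HH^{q'}(\oh_X(t-k))\neq 0$, where $q'=q+k-1<n$. Kodaira vanishing gives $t-k\geq 0$. Moreover,
\[q'+\beta(t-k)=q+\beta t-1+\frac{k}{c}\leq B.\]
So the induction hypothesis forces $q'=0$, that is, $q=0$ and $k=1$. In that case $\alpha\in V\cdot\HH^0(\oh_X(t-1))$, and by induction $\alpha$ is the restriction of a polynomial.
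\end{proof}

Taking $Q=0$, we obtain:

\begin{corollary}\label{cor-explicit}
Let $i\geq 1$ and $j\geq 0$ satisfy $i+(1-2^{-e})j\leq n-e-2^{e+1}$, and let $x_a$ be the roots of $N$. If $x_J\notin\{1,\dots,j\}$ for all $J\neq\varnothing$, then $\HH^i(I_X(j))=0$.
\end{corollary}

The second application excludes sections below the smallest root.

\begin{proposition}\label{prop-sections}
Assume that $n\geq 2e^2$. Let $E$ be an ample bundle on $X$ of rank at most $2^e$ that has roots. Let $t\geq 1$ be an integer smaller than the real part of every root of $E$, and assume that
\[(1-4^{-e})(t+4^e)\leq n-2^e.\]
Then $\HH^0(E^\vee(t))=0$.
\end{proposition}

\begin{proof}
Put $c=4^e$. By Lemma \ref{lem-sector}, the roots of $N$ have non-negative real part. So for $t'\leq t$, all roots of $\Lambda^aN^\vee\otimes E^\vee(t')$ have negative real part. By Proposition \ref{prop-nil}, $h^c$ annihilates $\HH^q(E^\vee(t'))$ for every $q$.

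Suppose that $\HH^0(E^\vee(t))\neq 0$, and apply Lemma \ref{lem-descent} repeatedly. Each application lowers the twist by some $1\leq k\leq c$, and raises the cohomological degree by $k-1\leq(1-1/c)k$. Stop as soon as the twist is non-positive. We obtain $\HH^q(E^\vee(t'))\neq 0$ with $-c<t'\leq 0$ and
\[q\leq(1-1/c)(t-t')\leq n-2^e.\]
This contradicts \eqref{eq-LP} for the ample bundle $E(-t')$.
\end{proof}

\section{Small roots of the normal bundle}\label{sec-small}

The goal of this section is the following theorem.

\begin{theorem}\label{thm-split}
For each $e\geq 2$, there is an integer $n_1(e)\geq 3e$ with the following property. If $n\geq n_1(e)$, then there is an exact sequence of vector bundles
\[0\to N_+\to N\to Q\to 0\]
in which every root of $N_+$ has real part greater than $\vartheta_en$, and $Q$ is an iterated extension of line bundles $\oh_X(b)$ with $b\geq 1$. Either $N_+$ or $Q$ may be zero.
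\end{theorem}

We prepare the proof with two lemmas. Throughout, $n\geq 3e$ and $x_1,\dots,x_e$ are the roots of $N$.

\subsection{Quotient sheaves}

Let $Q$ be a torsion-free quotient of $N$ of rank $k\geq 1$, with $c_1(Q)=\sigma H$. Since $Q(-1)$ is globally generated, $\sigma\geq k$. Resolve the rational section of the Grassmann bundle defined by $Q$. This gives a birational morphism $\mu\colon X'\to X$ from a smooth projective variety, which is an isomorphism where $Q$ is locally free, and a quotient bundle $\mu^*N\to Q'$ extending $Q$.

Put $M=c_1(Q')$, and define the Segre classes by $\sum_ts_t(Q')=c(Q'^\vee)^{-1}$. For $0\leq t\leq n$, set
\[m_t:=\langle M^t\rangle,\qquad s_t:=\langle s_t(Q')\rangle.\]
Thus $m_0=s_0=1$ and $m_1=s_1=\sigma$. Let $L$ be the linear functional on polynomials of degree at most $n$ given by $L(T^t)=m_t$.

\begin{lemma}\label{lem-quotient}\leavevmode
\begin{enumerate}[(a)]
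\item We have $0\leq s_t\leq m_t\leq\sigma^t$. If $2t\leq n-e$, then $m_t\in\ZZ$.
\item The functional $L$ vanishes on the multiples of $\prod_{|J|=k}(T-x_J)$.
\item The polynomial $\prod_{a=1}^e(1-x_az)\cdot\sum_ts_tz^t$ has no terms in degrees $e-k+1,\dots,n$.
\item If $\binom ek\leq n$ and $m_t=\sigma^t$ for all $t\leq\binom ek$, then $Q$ is locally free.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the zero scheme of the map $\Lambda^kN\to\det Q=\oh_X(\sigma)$. Then $I_Z\cdot\oh_{X'}=\oh_{X'}(-F)$ for an effective divisor $F$, and $M=\sigma H-F$.

(a) The bundle $Q'$ is globally generated, and $M^t$ is the sum of $s_t(Q')$ and other Schur classes. This gives $0\leq s_t\leq m_t$. Since $M$ is nef, $\sigma m_{t-1}-m_t=\langle F.M^{t-1}\rangle\geq 0$. If $2t\leq n-e$, then $\mu_*M^t\in\ZZ H^t$ by Theorem \ref{thm-BL}.

(b) The bundle $\mu^*\Lambda^kN^\vee\otimes\det Q'$ has a nowhere vanishing section. So its top Chern class $\prod_J(M-x_JH)$ is zero.

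(c) The kernel $S$ of $\mu^*N\to Q'$ has rank $e-k$, and $c(S^\vee)=c(\mu^*N^\vee)\sum_ts_t(Q')$.

(d) Suppose that $Z\neq\varnothing$, and let $t$ be its codimension. Then $t\leq\binom ek$. A general $t$-dimensional linear section of $X$ meets $Z$ in a non-empty finite scheme. The total Hilbert--Samuel multiplicity of its ideal equals $(\sigma^t-m_t)H^n$, and it is positive. This is a contradiction. So $Z=\varnothing$, the rational section of the Grassmann bundle is a morphism, and $Q$ is locally free.
\end{proof}

The next lemma says that a solution of a linear recurrence that grows more slowly than all the characteristic roots must start out very small.

\begin{lemma}\label{lem-recurrence}
Fix an integer $v\geq 1$ and a real number $\gamma>0$. There are constants $C>0$ and $0<\kappa<1$ with the following property. Let $R>0$, and let $p$ be a non-zero polynomial of degree at most $v$ whose zeros have modulus at least $(1+\gamma)R$. Let $\Phi$ be a linear functional on polynomials of degree at most $l$, where $l\geq 2v$. If $\Phi$ vanishes on the multiples of $p$ and $|\Phi(T^t)|\leq AR^t$ for all $t\leq l$, then
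\[|\Phi(1)|\leq CA\kappa^l.\]
\end{lemma}

\begin{proof}
After rescaling, we may assume $R=1$ and $p(0)=1$. The absolute values of the coefficients of $p$ then sum to at most $2^v$. The coefficients of $1/p=\sum_ta_tT^t$ satisfy $|a_t|\leq(t+1)^v(1+\gamma)^{-t}$.

Put $f=\sum_{t\leq l-v}a_tT^t$. The polynomial $1-pf$ has terms only in degrees $l-v+1,\dots,l$, and only the $a_t$ with $l-2v<t\leq l-v$ contribute to them. Hence
\[|\Phi(1)|=|\Phi(1-pf)|\leq A\,v\,2^v(l+1)^v(1+\gamma)^{2v-l}.\]
So any $\kappa$ strictly between $(1+\gamma)^{-1}$ and $1$ will do.
\end{proof}

\subsection{Comparing roots and slopes}

\begin{proof}[Proof of Theorem \ref{thm-split}]
Suppose that the theorem fails for some $e$. Then there is a sequence of subvarieties $X$ of codimension $e$, with $n\to\infty$, none of which satisfies the conclusion. All limits and all symbols $o(\cdot)$ and $O(\cdot)$ below refer to this sequence, and we discard finitely many of its terms whenever needed.

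Let $\xi_a=|x_a|$, and order the roots so that $\xi_1\leq\dots\leq\xi_e$. By Lemma \ref{lem-sector},
\begin{equation}\label{eq-real}
x_a/\xi_a\to 1.
\end{equation}
Let $1\leq\sigma_1\leq\dots\leq\sigma_e$ be the slopes of $N$. Call $k$ a \emph{break} if $k=e$ or $\sigma_k<\sigma_{k+1}$. For each break $k$, the Harder--Narasimhan filtration gives a torsion-free quotient $Q_k$ of $N$ with slopes $\sigma_1,\dots,\sigma_k$.

After passing to a subsequence, we may assume that the set of breaks is constant, and that all ratios $\xi_a/\xi_b$, $\sigma_a/\xi_b$ and $\xi_a/n$ converge in $[0,\infty]$.

\medskip
\textbf{Claim 1.} \emph{For every $k$, we have $\sigma_1+\dots+\sigma_k\geq(1-o(1))(\xi_1+\dots+\xi_k)$.}

Let $k$ be a break, and put $\sigma=\sigma_1+\dots+\sigma_k$. By \eqref{eq-real}, every $J$ with $|J|=k$ satisfies $|x_J|\geq(1-o(1))(\xi_1+\dots+\xi_k)$. If the claim fails, there is a fixed $\gamma>0$ with $|x_J|\geq(1+\gamma)\sigma$ for all such $J$. By Lemma \ref{lem-quotient}(a) and (b), we may apply Lemma \ref{lem-recurrence} to the functional $L$ of $Q_k$, with $R=\sigma$ and $A=1$. This gives $1=L(1)\leq C\kappa^n$, which is absurd.

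The claim for the other $k$ follows. Indeed, $\sigma_1+\dots+\sigma_k$ is affine in $k$ between consecutive breaks and between $0$ and the first break, while $\xi_1+\dots+\xi_k$ is convex in $k$. \qed

\medskip
\textbf{Claim 2.} \emph{For every $a$, we have $\sigma_a/\xi_a\to 1$.}

Call a break $k$ \emph{separated} if $k=e$, or if both $\xi_k$ and $\sigma_k$ are $o(\xi_{k+1})$. We first show that a separated break satisfies
\begin{equation}\label{eq-scale}
\sigma_a=\xi_a+o(\xi_k)\qquad\text{for all }a\leq k.
\end{equation}

Use the notation of Lemma \ref{lem-quotient} for $Q_k$, and put $R=\max\{\xi_k,\sigma\}$. Define $u_t$ by
\[\sum_tu_tz^t=\prod_{a\leq k}(1-x_az)\cdot\sum_ts_tz^t.\]
By Lemma \ref{lem-quotient}(a), $u_t=O(R^t)$ for each fixed $t$. By Lemma \ref{lem-quotient}(c), the coefficient of $z^{e-k+t}$ in $\prod_{a>k}(1-x_az)\cdot\sum_iu_iz^i$ vanishes for $t=1,2$. Divide this relation by $\prod_{a>k}(-x_a)$. It then expresses $u_t$ as a linear combination of $u_{t+1},\dots,u_{t+e-k}$, in which $u_{t+i}$ has coefficient $O(\xi_{k+1}^{-i})$. For $k=e$ it says that $u_t=0$. Since $k$ is separated, we get $u_1=o(R)$ and $u_2=o(R^2)$. Therefore
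\[\sigma=s_1=\sum_{a\leq k}x_a+o(R),\qquad s_2=\sum_{a\leq b\leq k}x_ax_b+o(R^2).\]
The first equation shows that $R=O(\xi_k)$.

Now $2\ch_2(Q')=2s_2(Q')-M^2$. So Lemma \ref{lem-bog} and the inequality $m_2\leq\sigma^2$ give
\[\sum_{a\leq k}\sigma_a^2\geq 2s_2-m_2\geq 2s_2-\sigma^2=\sum_{a\leq k}\xi_a^2+o(\xi_k^2).\]
Together with Claim 1 and the formula for $\sigma$, this shows that the limits of $\sigma_a/\xi_k$ and $\xi_a/\xi_k$, for $a\leq k$, satisfy the hypotheses of Lemma \ref{lem-major}. This proves \eqref{eq-scale}.

Let $k'$ be the largest index with $\xi_{k'}=o(\xi_k)$, or $k'=0$ if there is none. By \eqref{eq-scale}, we have $\sigma_a/\xi_a\to 1$ for $k'<a\leq k$, and $\sigma_a=o(\xi_k)$ for $a\leq k'$. So if $k'>0$, then $k'$ is again a separated break. Starting from $k=e$ and repeating, we obtain the claim. \qed

\medskip
\textbf{Claim 3.} \emph{Assume that $\xi_k=O(n)$, and that $k=e$ or $\lim\xi_{k+1}/\xi_k>1$. Then $k$ is a break, and $Q_k$ is a vector bundle with roots $x_1,\dots,x_k$.}

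We may assume $k<e$. By Claim 2, $k$ is a break. Use the notation of Lemma \ref{lem-quotient} for $Q_k$. Put $J_0=\{1,\dots,k\}$ and $R=\max\{\sigma,|x_{J_0}|\}$. Then
\[R=(1+o(1))(\xi_1+\dots+\xi_k)=O(n).\]
By \eqref{eq-real} and the gap between $\xi_k$ and $\xi_{k+1}$, there is a fixed $\gamma>0$ such that
\begin{equation}\label{eq-gap}
|x_J|\geq(1+\gamma)R\qquad\text{for }|J|=k,\ J\neq J_0.
\end{equation}

Fix $t\geq 0$, and apply Lemma \ref{lem-recurrence} to
\[\Phi(f)=L\big(T^t(T-x_{J_0})f\big),\qquad p=\prod_{J\neq J_0}(T-x_J),\]
with $l=n-t-1$ and $A=2R^{t+1}$. We get
\[m_{t+1}-x_{J_0}m_t=O(n^{t+1}\kappa^n).\]
The case $t=0$ says that $\sigma-x_{J_0}=O(n\kappa^n)$. Hence $m_{t+1}-\sigma m_t\to 0$ for every fixed $t$. These numbers are integers by Lemma \ref{lem-quotient}(a), so they eventually vanish. Thus $m_t=\sigma^t$ for $t\leq\binom ek$, and $Q_k$ is locally free by Lemma \ref{lem-quotient}(d).

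By the Whitney formula, the roots of $Q_k$ form a subfamily $(x_a)_{a\in J}$ with $x_J=\sigma$. By \eqref{eq-gap}, $J=J_0$. \qed

\medskip
\textbf{Claim 4.} \emph{If $\xi_a=O(n)$, then $x_a$ is a positive integer.}

Let $k'+1,\dots,k$ be the indices $i$ with $\xi_i/\xi_a\to 1$, and put $Q_0=0$. By Claim 3, the kernel $G$ of $Q_k\to Q_{k'}$ is a vector bundle with roots $x_{k'+1},\dots,x_k$. Put $b=\lfloor\xi_a\rfloor$. The roots $y_i=x_i-b$ of $G(-b)$ are $o(n)$.

Let $l=\lfloor n/5\rfloor$, and consider the integer-valued polynomial
\[f(T)=\binom{T+l}{2l+1}=\frac{T}{(2l+1)!}\prod_{m=1}^l(T^2-m^2).\]
The product formula for $\sinh$ gives, for every $y\in\CC$,
\[|f(y)|\leq\frac{(l!)^2}{(2l+1)!}\,|y|\prod_{m\geq 1}\Big(1+\frac{|y|^2}{m^2}\Big)\leq 4^{-l}\exp(\pi|y|).\]
So $\sum_iy_i^sf(y_i)\to 0$ for each $0\leq s<e$. By Lemma \ref{lem-integral} these sums are integers, so they eventually vanish. A Vandermonde determinant now shows that $f(y_i)=0$ for all $i$. Thus $x_a$ is an integer, and it is positive by \eqref{eq-real}. \qed

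\medskip
Now let $k$ be the number of indices $a$ with $\lim\xi_a/n\leq\vartheta_e$. Put $Q=0$ if $k=0$. Otherwise Claim 3 applies, and we put $Q=Q_k$. The kernel $N_+$ of $N\to Q$ has roots $x_{k+1},\dots,x_e$, and by \eqref{eq-real} their real parts eventually exceed $\vartheta_en$. So the following claim contradicts the choice of our sequence, and finishes the proof.

\medskip
\textbf{Claim 5.} \emph{If $k\geq 1$, then $Q$ is an iterated extension of the line bundles $\oh_X(x_1),\dots,\oh_X(x_k)$.}

By Claim 4, $x_1\leq\dots\leq x_k$ are positive integers. We show that
\begin{equation}\label{eq-exact}
\sigma_1+\dots+\sigma_l\geq x_1+\dots+x_l\qquad\text{for all }l\leq k.
\end{equation}
For $l=k$ both sides equal $\langle c_1(Q)\rangle$. As in Claim 1, it is enough to treat the breaks $l<k$.

Suppose that \eqref{eq-exact} fails for such an $l$, and put $t=\sigma_1+\dots+\sigma_l$. The quotient $Q\to Q_l$ gives a non-zero section of $(\Lambda^lQ)^\vee(t)$. The positive integer $t$ is smaller than every root of the ample bundle $\Lambda^lQ$. Since $l\leq e-1$, we have
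\[t\leq(e-1)(\vartheta_e+o(1))n=(1+4^{-e}+o(1))n.\]
Hence
\[(1-4^{-e})(t+4^e)\leq(1-16^{-e}+o(1))n\leq n-2^e.\]
This contradicts Proposition \ref{prop-sections}, and proves \eqref{eq-exact}.

By Lemma \ref{lem-bog}, $\sum_{a\leq k}x_a^2=\langle 2\ch_2(Q)\rangle\leq\sum_{a\leq k}\sigma_a^2$. So Lemma \ref{lem-major} gives $\sigma_a=x_a$ for all $a\leq k$, and Lemma \ref{lem-equality} applies to $Q$.
\end{proof}

\begin{remark}
The value of $\vartheta_e$ is used only in Claim 5, where we descend on an exterior power of order up to $e-1$. This is the one place in the proof of Theorem \ref{intro-main} where the factor $e-1$ enters.
\end{remark}

\section{Codimension two}\label{sec-codim2}

In this section $e=2$. We say that $X$ is \emph{subcanonical} if $\det N\cong\oh_X(m)$ for some integer $m$. By Theorem \ref{thm-BL}, this always holds when $n\geq 4$.

\begin{theorem}\label{thm-codim2}
Let $X\subset\PP^{n+2}$ be smooth and subcanonical, of dimension $n\geq 2$.
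\begin{enumerate}[(a)]
\item We have $\HH^i(I_X(j))=0$ for all $i\geq 1$ and $j\geq 0$ with $2i+j\leq 2n-1$.
\item If $X$ is not a complete intersection, then $\HH^0(I_X(2n-1))=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $X$ is not a complete intersection. Let $d=\deg X$, and note that $m>0$. The Serre correspondence \cite[Section I.5]{OSS} gives a non-split rank two bundle $F$ on $\PP$ with an exact sequence
\[0\to\oh_{\PP}(-m)\to F\to I_X\to 0.\]
We have $c_2(F(t))=p(t)H^2$, where $p(t)=t^2-mt+d$. The map $\HH^i(F(t))\to\HH^i(I_X(t))$ is bijective for $1\leq i\leq n$ and surjective for $i=0$.

Let $w$ be the smallest positive integer zero of $p$, with $w=\infty$ if there is none.

\medskip
\textbf{Claim.} \emph{We have $\HH^i(F(t))=0$ for $i\geq 0$, $-1\leq t<w$ and $2i+t\leq 2n-1$.}

For $i=0$ and $t\leq 0$ this is clear. For $t=-1$ and $1\leq i\leq n$ it is Kodaira vanishing. For $t=0$ and $1\leq i\leq n-1$ it follows from Theorem \ref{thm-BL}.

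Let $1\leq t<w$, and argue by induction on $t$. Since $p(t)\neq 0$, Lemma \ref{lem-CH} shows that $h^2$ annihilates $\HH^i(F(t))$. If this group were non-zero, then by Lemma \ref{lem-descent} one of
\[\HH^i(F(t-1)),\qquad\HH^{i+1}(F(t-2))\]
would be non-zero. Both vanish by the induction hypothesis. \qed

\medskip
It remains to show that $w\geq 2n$. Suppose that $w\leq 2n-1$. The other zero $w'=m-w$ of $p$ is an integer, and it is positive because $ww'=d$. So $w\leq m/2\leq w'$ and $m^2-4d\geq 0$. A stable rank two bundle on $\PP$ satisfies $c_1^2<4c_2$ \cite{Bar77}. Hence $F$ is not stable, and the least integer $t$ with $\HH^0(F(t))\neq 0$ satisfies $t\leq m/2$.

By the Claim, $t\geq w$, and therefore $p(t)\leq 0$. By the minimality of $t$, the zero scheme of a non-zero section of $F(t)$ is either empty, or of codimension two and degree $p(t)>0$. So it is empty, and $F$ splits. This is a contradiction.
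\end{proof}

\begin{remark}
For $n=2$ the range in (a) cannot be enlarged. An abelian surface $X\subset\PP^4$ of degree $10$ has $h^0(\oh_X(2))=20>15$, so $\HH^1(I_X(2))\neq 0$.
\end{remark}

\section{Applications}\label{sec-app}

We now combine the results of Sections \ref{sec-descent} and \ref{sec-small}.

\begin{theorem}\label{thm-main}
Let $X\subset\PP^{n+e}$ be smooth of dimension $n\geq n_1(e)$. Then $\HH^i(I_X(j))=0$ whenever
\[i\geq 1,\qquad 0\leq j\leq\vartheta_en,\qquad i+(1-2^{-e})j\leq n-e-2^{e+1}.\]
\end{theorem}

\begin{proof}
Take the exact sequence of Theorem \ref{thm-split}. The roots $y_a$ of $N_+$ have real part greater than $j$, and the line bundles that make up $Q$ have positive degrees $b_a$. So $y_J+b_K$ has real part greater than $j$ whenever $J\neq\varnothing$, and Proposition \ref{prop-ideal} applies.
\end{proof}

\begin{corollary}\label{cor-conj}
Conjecture \ref{conj} holds for $e=2$ in every dimension, and for $e\geq 3$ whenever
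\[n\geq n_0(e):=\max\{n_1(e),\,2e+2^{e+2}\}.\]
For $e\geq 3$ and $n\geq n_0(e)$, the vanishing also holds in the boundary case $i+j=n/(e-1)$.
\end{corollary}

\begin{proof}
Let $e\geq 3$ and $i+j\leq n/(e-1)$. Then $j\leq\vartheta_en$ and $i+j\leq n/2\leq n-e-2^{e+1}$. So Theorem \ref{thm-main} applies.

Let $e=2$ and $i+j<n$. If $n\geq 4$, then $2i+j\leq 2n-2$, and Theorem \ref{thm-codim2} applies. If $n\leq 3$, then either $j=0$, which is covered by Theorem \ref{thm-BL}, or $(n,i,j)=(3,1,1)$, which is Zak's theorem \cite{Zak}.
\end{proof}

\end{document}
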